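\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\md}{\operatorname{mod}}

\begin{document}
\title[Uniqueness for Liouville systems]{Uniqueness of solutions to Liouville systems without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Radial solutions of a Liouville system with a symmetric non-negative matrix are determined, up to scaling, by their masses. We study uniqueness when no symmetry is available. On the sphere, under a curvature condition that allows any number of conical singularities of angle less than $2\pi$, we give a necessary and sufficient condition for existence and prove that the solution is unique and non-degenerate. This extends the theorem of Troyanov and Luo--Tian to all such systems. On simply connected domains we prove a sharp Bol isoperimetric inequality for each component. We also prove uniqueness for the Dirichlet problem below a total mass which is optimal for two equations, for positive semidefinite matrices and for matrices with one positive eigenvalue. In contrast with Suzuki's theorem for one equation, uniqueness does not hold in the whole subcritical region.
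\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the two dimensional Liouville system
\begin{equation}\label{sys}
\Delta u_i+\sum_{j=1}^na_{ij}h_je^{u_j}=0,\qquad i\in I=\{1,\dots,n\},
\end{equation}
where the $h_j$ are positive weights and
\begin{equation}\label{mat}
A=(a_{ij})\ \mbox{is symmetric, non-negative, irreducible and not zero.}
\end{equation}
We assume (\ref{mat}) throughout. Such systems describe equilibria of several species that attract each other through the logarithmic potential. They occur in chemotaxis, in plasma physics and in Chern--Simons theory; see \cite{CK,CSW,LZ1}.

For a vector of masses $\rho=(\rho_1,\dots,\rho_n)$, $\rho_i>0$, and for $J\subset I$ we write
$$
|\rho|=\sum_i\rho_i,\qquad m_i=\sum_ja_{ij}\rho_j,\qquad
\Lambda_J(\rho)=8\pi\sum_{i\in J}\rho_i-\sum_{i,j\in J}a_{ij}\rho_i\rho_j .
$$
We call $\rho$ \emph{subcritical} if $\Lambda_J(\rho)>0$ for all $J\ne\emptyset$. We denote by $\Pi$ the set where $\Lambda_I=0$ and $\Lambda_J>0$ for all $\emptyset\ne J\subsetneq I$. After the work of Chanillo--Kiessling \cite{CK}, entire solutions were classified in \cite{CSW} and \cite{LZ1}:

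\medskip
\emph{{\bf Theorem A} (Chipot--Shafrir--Wolansky, Lin--Zhang) Let $A$ be invertible and $h_i\equiv1$. Then (\ref{sys}) has a solution on $\mathbb R^2$ with $\int e^{u_i}=\rho_i$ if and only if $\rho\in\Pi$. The solution is radial about a point, and it is unique up to translation and scaling.}
\medskip

Theorem A underlies the blow-up analysis and the degree theory of Liouville systems \cite{LZ2,GZ,HZ,AFHZ}. A degree counts solutions with signs, however, and does not say how many there are. The uniqueness in Theorem A is a statement about ordinary differential equations, and so is its extension to one singular source \cite{LZ3}; see \cite{CLZ1} for radial symmetry when the singular exponents are small. Without symmetry, the results we know of concern the local uniqueness of bubbling solutions \cite{CLZ2} or special systems of two equations \cite{GJM}.

For one equation there are two global uniqueness theorems that need no symmetry. The first is proved in \cite{Tr,LT}; see also \cite{BGJM}. The second is proved in \cite{Su,CCL}; see also \cite{BL,GM}.

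\medskip
\emph{{\bf Theorem B} (Troyanov, Luo--Tian) Fix $N\ge3$ points on the sphere and $\gamma_1,\dots,\gamma_N\in(0,1)$ with $\sum\gamma_s<2$. A conformal metric of curvature one with cone angles $2\pi(1-\gamma_s)$ at these points exists if and only if $\gamma_s<\sum_{t\ne s}\gamma_t$ for every $s$. It is unique.}

\medskip
\emph{{\bf Theorem C} (Suzuki, Chang--Chen--Lin) Let $\Omega$ be bounded, smooth and simply connected, let $\log h$ be smooth and subharmonic, and let $0<\rho<8\pi$. Then $\Delta u+\rho he^u/\int_\Omega he^u=0$ has exactly one solution with $u=0$ on $\partial\Omega$.}
\medskip

We shall see that Theorem B extends completely to systems. So does Bol's isoperimetric inequality, on which Theorem C rests. Theorem C itself extends only in part.

Let $S^2$ be the round sphere of area one, and consider
\begin{equation}\label{sph}
\Delta u_i+\sum_ja_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_{S^2}h_je^{u_j}}-1\Big)=0\quad\mbox{on }S^2,\quad i\in I.
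\end{equation}
We assume that $\log h_i\in L^1$ and that
\begin{equation}\label{curv}
\theta_i:=8\pi-m_i-\Delta\log h_i\ \mbox{ is a non-negative measure},\qquad \theta_i(\{p\})<4\pi\ \ \forall p .
\end{equation}
The bound on the atoms only says that $h_i$ is integrable. Solutions are continuous functions, and two solutions that differ by a constant vector are identified.

\begin{thm}\label{main}
Suppose that (\ref{curv}) holds and that $\bigcup_i\operatorname{supp}\theta_i$ contains at least three points. Then (\ref{sph}) has a solution if and only if
\begin{equation}\label{stab}
\Lambda_{J,p}(\rho):=\Lambda_J(\rho)-2\sum_{i\in J}\theta_i(\{p\})\rho_i>0\qquad\forall p\in S^2,\ \ \forall\,\emptyset\ne J\subset I .
\end{equation}
The solution is unique and non-degenerate, and it minimizes the free energy (\ref{free}).
\end{thm}

For example, if the $h_i$ are smooth and $m_i+\Delta\log h_i<8\pi$ for all $i$, there is exactly one solution. The constant $8\pi$ cannot be increased (Remark \ref{sharp}). When the $\theta_i$ are sums of Dirac masses, stereographic projection turns Theorem \ref{main} into a classification of entire solutions with arbitrarily many sources.

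\begin{cor}\label{plane}
Let $p_1,\dots,p_N\in\mathbb R^2$ be distinct and $p_0=\infty$. Let $\gamma_{is}\in[0,1)$ satisfy $m_i=4\pi(2-\sum_{s=0}^N\gamma_{is})$ for all $i$, and suppose that at least three of the points $p_s$ carry a non-zero $\gamma_{is}$. Consider
$$
\Delta U_i+\sum_ja_{ij}e^{U_j}=-4\pi\sum_{s=1}^N\gamma_{is}\delta_{p_s}\quad\mbox{in }\mathbb R^2,\qquad\int_{\mathbb R^2}e^{U_i}=\rho_i,
$$
with $U_i=-2\gamma_{is}\log|x-p_s|+O(1)$ near $p_s$ and $U_i=-(4-2\gamma_{i0})\log|x|+O(1)$ near $\infty$. A solution exists if and only if
$$
8\pi\sum_{i\in J}(1-\gamma_{is})\rho_i>\sum_{i,j\in J}a_{ij}\rho_i\rho_j\qquad\mbox{for }0\le s\le N,\ \ \emptyset\ne J\subset I,
$$
and then it is unique.
\end{cor}

For $n=1$ this is Theorem B. The corollary complements the radial theory of \cite{CSW,LZ1,LZ3}, which allows at most two singular points on the sphere but also allows angles larger than $2\pi$.

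Next let $\Omega\subset\mathbb R^2$ be a bounded, smooth, simply connected domain with Green's operator $G$. For $v=(v_1,\dots,v_n)$ let $k(v)$ be the norm of the self-adjoint operator
$$
\psi\mapsto\Big(\sum_ja_{ij}G(e^{v_j}\psi_j)\Big)_{i\in I}\quad\mbox{on }\ \bigoplus_iL^2(\Omega,e^{v_i}dx).
$$
Thus $1/k(v)$ is the principal Dirichlet eigenvalue of $-\Delta\psi_i=\lambda\sum_ja_{ij}e^{v_j}\psi_j$. Our second theorem compares an arbitrary subsolution with a radial solution in the unit disc $B_1$.

\begin{thm}\label{bol}
Let $\rho$ be subcritical. There is exactly one radial $V\in C^2(\bar B_1)^n$ with
$$\Delta V_i+\sum_ja_{ij}e^{V_j}=0,\qquad \int_{B_1}e^{V_i}=\rho_i .$$
If $v\in C^2(\bar\Omega)^n$ satisfies
\begin{equation}\label{sub}
-\Delta v_i\le\sum_ja_{ij}e^{v_j}\ \mbox{ in }\Omega,\qquad\int_\Omega e^{v_i}\le\rho_i,\qquad i\in I,
\end{equation}
then for every $i\in I$:
\begin{enumerate}
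\item $\displaystyle\Big(\int_{\partial\Omega}e^{v_i/2}\Big)^2\Big/\int_\Omega e^{v_i}\ \ge\ \Big(\int_{\partial B_1}e^{V_i/2}\Big)^2\Big/\int_{B_1}e^{V_i}$;
\item $\sum_ja_{ij}G(e^{v_j})\le V_i(0)-V_i(1)$ in $\Omega$;
\item $k(v)\le k(V)$.
\end{enumerate}
\end{thm}

All three inequalities are attained by $v=V$. If the masses of $v$ equal $\rho$, we can add the inequalities (1) and use the Pohozaev identity (\ref{poh}) to get
$$\sum_i\Big(\int_{\partial\Omega}e^{v_i/2}\Big)^2\ge\frac12\Lambda_I(\rho).$$
For $n=1$ this is Bol's inequality, and (2), (3) are inequalities of Bandle \cite{Ba}.

We now turn to the Dirichlet problem
\begin{equation}\label{dir}
\Delta u_i+\sum_ja_{ij}\rho_j\frac{h_je^{u_j}}{\int_\Omega h_je^{u_j}}=0\ \mbox{ in }\Omega,\qquad u_i=0\ \mbox{ on }\partial\Omega ,
\end{equation}
with positive $h_i\in C^2(\bar\Omega)$. It is solvable for all subcritical $\rho$ \cite{CSW}. If the $\log h_i$ are subharmonic, part (2) of Theorem \ref{bol} gives the bound $0\le u_i\le V_i(0)-V_i(1)$, which depends neither on the domain nor on the weights. Put
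$$
\kappa(A)=\min\{\max_ib_{ii}:\ B=(b_{ij})\mbox{ and }B-A\mbox{ are positive semidefinite}\}.
$$

\begin{thm}\label{suz}
Let every $\log h_i$ be subharmonic. Then (\ref{dir}) has exactly one solution, and it is non-degenerate, in each of the following cases:
\begin{enumerate}
\item[(a)] $|\rho|<8\pi/\kappa(A)$;
\item[(b)] $\rho$ is subcritical and $k(V)<1$.
\end{enumerate}
If $A$ is positive semidefinite or has exactly one positive eigenvalue, then $\kappa(A)=\max\{x^TAx:\ x_i\ge0,\ \sum x_i=1\}$, and the bound in (a) cannot be increased.
\end{thm}

The last statement covers all systems of two equations. It also covers the strongly interacting systems of \cite{LZ2}, for which (a) reads $|\rho|<8\pi\sum_{i,j}a^{ij}$ with $(a^{ij})=A^{-1}$ (Remark \ref{H2}). Theorem C suggests that uniqueness should hold for all subcritical masses. This is false.

\begin{thm}\label{fail}
Let $\rho^*\in\Pi$, and suppose that the numbers $m_i^*=\sum_ja_{ij}\rho_j^*$ are not all equal. For every $t<1$ close enough to $1$ there is a bounded, smooth, simply connected domain on which (\ref{dir}), with $h_i\equiv1$ and the subcritical masses $t\rho^*$, has at least two solutions.
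\end{thm}

If $A$ is invertible, at most one point of $\Pi$ escapes the hypothesis. We do not determine the exact region of uniqueness for (\ref{dir}).

The known arguments for one equation meet a basic obstacle in a system: different components have different level sets and nodal sets. We get around it in two ways.

On the sphere we use no level sets. We apply Bochner's formula to each component in its own metric, and the symmetry of $A$ turns the sum of the coupling terms into a sum of squares. The scheme of a Bochner inequality followed by backward continuation is that of Bando--Mabuchi \cite{BM} for K\"ahler--Einstein metrics. See \cite{Be} for the free energy in that setting, and \cite{HW} for coupled K\"ahler--Einstein metrics, which correspond to $a_{ij}\equiv1$. The coercivity we need is a version, for measures $\theta_i$, of inequalities in \cite{CSW,SW,Bat}.

On domains we measure the level sets of all components with one common scale, their capacity. The tools are isocapacitary estimates in the spirit of Maz'ya \cite{Ma} and a Talenti type comparison \cite{Ta}. For radial solutions we use a form of McCann's displacement convexity \cite{Mc}. Case (a) of Theorem \ref{suz} is a reduction to the scalar Bol inequality, an idea that appears for two equations in \cite{GJM}.

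Section two contains the proof of Theorem \ref{main} and Corollary \ref{plane}, and section three that of Theorem \ref{bol}. Theorems \ref{suz} and \ref{fail} are proved in section four. Two identities are derived in the appendix.

\section{Proof of Theorem \ref{main}}

The first two lemmas will also be used for (\ref{dir}), so we let $\Sigma$ be either $S^2$ or a bounded smooth domain. In a domain we set $\theta_i=0$. Let $G(x,y)$ be the Green's function of $-\Delta$. On $S^2$ we add a constant to make it non-negative. We write $Gf=\int G(\cdot,y)f(y)dy$ and $G(f,g)=\int gGf$. On $S^2$ we have $\log h_i=G\theta_i+$const. Hence $h_i$ has a positive lower bound, and $h_i\in L^q$ for some $q>1$ by the Brezis--Merle inequality \cite{BrM}. We decrease $q$ when needed.

For $u\in C(\bar\Sigma)^n$ put
$$
\mu_i(u)=\rho_i\frac{h_ie^{u_i}}{\int h_ie^{u_i}},\qquad T(u)_i=\sum_ja_{ij}G\mu_j(u).
$$
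The map $T$ is smooth and compact, and it depends smoothly on $A$ and on $h\in(L^q)^n$. Solutions correspond to fixed points of $T$. A solution is \emph{non-degenerate} if $\mathrm{Id}-DT(u)$ is injective, hence invertible.

A \emph{variation} of a solution is a $\psi\in C(\bar\Sigma)^n$ with $\int\mu_i\psi_i=0$ for all $i$. The solution is \emph{stable} if
$$
Q(\psi):=\sum_i\int\mu_i\psi_i^2-\sum_{i,j}a_{ij}G(\mu_i\psi_i,\mu_j\psi_j)\ge0
$$
for all variations. If a solution is degenerate, we can subtract the $\mu_i$-averages from an element of the kernel. This gives a variation $\psi\ne0$ with
\begin{equation}\label{ker}
\psi_i=\sum_ja_{ij}G(\mu_j\psi_j)+\mbox{const},\qquad Q(\psi)=0 .
\end{equation}

A \emph{density} is a vector $\mu$ of non-negative functions with $\int\mu_i=\rho_i$ and $S(\mu):=\sum_i\int\mu_i\log_+\mu_i<\infty$. Its free energy is
\begin{equation}\label{free}
F=H-E,\qquad H(\mu)=\sum_i\int\mu_i\log\frac{\mu_i}{h_i},\qquad E(\mu)=\frac12\sum_{i,j}a_{ij}G(\mu_i,\mu_j).
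\end{equation}
For small $\epsilon>0$, $\int h_ie^{\epsilon G(x,\cdot)}$ is bounded uniformly in $x$. Jensen's inequality therefore gives
\begin{equation}\label{jen}
0\le\epsilon\,G\mu_i(x)\le\int\mu_i\log\frac{\mu_i}{h_i}+C .
\end{equation}
The same holds with $h_i$ replaced by $1$. In particular $G\mu_i$ is bounded, and $F(\mu)$ is finite, for every density.

\begin{lem}\label{coer}
Suppose that $\theta_i\ge0$, that $\log h_i-G\theta_i$ is bounded, and that (\ref{stab}) holds. Then $F\ge cS-C$ for some $c>0$. The energy $E$ is continuous under weak $L^1$ convergence on sets where $S$ is bounded. The minimum of $F$ is attained, and every minimizer equals $\mu(u)$ for a solution $u$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{coer}:} Only finitely many atoms exceed a given size, so $\inf_p\Lambda_{J,p}>0$. Each $p$ has neighborhoods whose $\theta_i$-measure is as close as we wish to $\theta_i(\{p\})$. By compactness there are $c,r_0>0$ such that for every ball $B$ of radius $r_0$
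\begin{equation}\label{box}
2\sum_i\theta_i(B)\sigma_i+\sum_{i,j}a_{ij}\sigma_i\sigma_j\le(8\pi-c)\sum_i\sigma_i,\qquad 0\le\sigma_i\le\rho_i .
\end{equation}
Indeed, the difference of the two sides is convex in each $\sigma_i$. So it suffices to check the vertices of the box, where (\ref{stab}) applies.

Fix a small $\epsilon>0$. There is $r_1\in(0,1)$ such that, if $d(x,y)<r_1$, the centers $z$ with $x,y\in B(z,r_0)$ fill a set of area at least $|B_{r_0}|/(1+\epsilon)$. Let $0\le\nu_i\le\mu_i$. We apply (\ref{box}) with $\sigma_i=\int_{B(z,r_0)}\nu_i$ and integrate in $z$. For $r\le r_1$ this gives
\begin{align*}
P_r(\nu)&:=2\sum_i(\nu_i\otimes\theta_i)\{d<r\}+\sum_{i,j}a_{ij}(\nu_i\otimes\nu_j)\{d<r\}\\
&\le(1+\epsilon)(8\pi-c)\sum_i\int\nu_i .
\end{align*}
Let $\mu_i^r$ be the restriction of $\mu_i$ to the set where $\mu_i>r^{-2(1-\epsilon)}$. The rest of $\mu_i$ has mass at most $\pi r^{2\epsilon}$ in any ball of radius $r$. Hence $P_r(\mu)\le P_r(\mu^r)+Cr^{2\epsilon}$. Moreover
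$$
\int_0^1\sum_i\int\mu_i^r\,\frac{dr}r=\frac{S(\mu)}{2(1-\epsilon)},\qquad G(x,y)\le\frac1{2\pi}\int_0^{r_1}1_{\{d(x,y)<r\}}\frac{dr}r+C .
$$
Therefore
$$
\sum_i\int\mu_i\log h_i+E(\mu)\le\frac1{4\pi}\int_0^{r_1}P_r(\mu)\frac{dr}r+C\le\frac{1+\epsilon}{1-\epsilon}\Big(1-\frac c{8\pi}\Big)S(\mu)+C .
$$
For small $\epsilon$ this proves the first assertion.

By the same decomposition, the scales $r<r_2$ contribute at most
$$CS(\mu)\sup_{x,i}\int_{B(x,r_2)}\mu_i+Cr_2^{2\epsilon}$$
to $E$. This tends to $0$ with $r_2$, uniformly where $S$ is bounded. So $E$ is there a uniform limit of energies with bounded kernels, and it is weakly continuous. Since $H$ is weakly lower semicontinuous, a minimizer $\mu$ exists.

Put $u_i=\sum_ja_{ij}G\mu_j$ and $\nu=\mu(u)$. By the convexity of $H$,
$$
F((1-s)\mu+s\nu)\le F(\mu)-s\sum_i\int\mu_i\log\frac{\mu_i}{\nu_i}+O(s^2).
$$
The sum is positive unless $\mu=\nu$. Hence $\mu=\mu(u)$ and $u=T(u)$. $\Box$

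\begin{lem}\label{cont}
Suppose that for each $t\in(0,1]$ every solution of the system with matrix $tA$ is stable and non-degenerate. Then the system with matrix $A$ has at most one solution.
\end{lem}

\noindent{\bf Proof of Lemma \ref{cont}:} A solution for $t=1$ lies on a maximal $C^1$ curve $u(t)=tT(u(t))$, $t_0<t\le1$, with $t_0\ge0$. Along the curve $\dot\mu_i=\mu_i\psi_i$, where $\psi_i$ is $\dot u_i$ minus its $\mu_i$-average. Differentiate $u_i=t\sum_ja_{ij}G\mu_j$, multiply by $\dot\mu_i$, integrate and sum. We find that $\frac d{dt}E(\mu)$ equals the form $Q(\psi)$ of the matrix $tA$, which is non-negative. Hence
$$
\frac d{dt}H(\mu)=\sum_i\int u_i\dot\mu_i=t\frac d{dt}E(\mu)\ge0 .
$$
So $H$ is bounded above on the curve. By (\ref{jen}) the curve is bounded, and therefore precompact.

Any limit point as $t\downarrow t_0$ is a non-degenerate solution. The implicit function theorem then shows that $t_0=0$ and that the curve extends to $u(0)=0$. Two such curves agree at $t=0$. The set where they agree is closed, and it is open by non-degeneracy. So they agree at $t=1$. $\Box$

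\medskip

From now on in this section $\Sigma=S^2$. By (\ref{sph}) and (\ref{curv}), every solution satisfies
\begin{equation}\label{ric}
8\pi-\Delta\log\mu_i=\sum_ja_{ij}\mu_j+\theta_i .
\end{equation}
The next lemma is the main step.

\begin{lem}\label{key}
Under the assumptions of Theorem \ref{main}, every solution of (\ref{sph}) is stable and non-degenerate.
\end{lem}

\noindent{\bf Proof of Lemma \ref{key}:} Let $\psi$ be a variation. Put
$$\varphi_i=G(\mu_i\psi_i)\in W^{2,q},\qquad X_i=\nabla\varphi_i/\mu_i .$$
If $X$ is a vector field and $\xi=X^1+\sqrt{-1}X^2$ in a conformal coordinate $z$, we write $|\bar\partial X|=|\partial\xi/\partial\bar z|$. This does not depend on the coordinate. We claim that for some $c>0$
\begin{equation}\label{boc}
\int\mu_i\psi_i^2\ge\sum_ja_{ij}\int\mu_i\mu_j|X_i|^2+c\int|\bar\partial X_i|^2 .
\end{equation}

For smooth data this follows from (\ref{ric}) and the Bochner identity (\ref{bochner}). In general let $e^{\delta\Delta}$ be the heat semigroup and $\mu_i^\delta=\exp(e^{\delta\Delta}\log\mu_i)$. These functions have a uniform positive lower bound. By Jensen's inequality they are bounded in $L^{q'}$ for some $q'>q$, so they converge to $\mu_i$ in $L^q$. By (\ref{ric}),
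$$
8\pi-\Delta\log\mu_i^\delta\ge e^{\delta\Delta}\sum_ja_{ij}\mu_j\ge0 .
$$
Choose smooth $\psi_i^\delta\to\psi_i$ uniformly with $\int\mu_i^\delta\psi_i^\delta=0$, and define $\varphi_i^\delta$ and $X_i^\delta$ accordingly. Then $\varphi_i^\delta\to\varphi_i$ in $W^{2,q}$. Along a subsequence $X_i^\delta\to X_i$ in $L^2$ and almost everywhere. Apply (\ref{bochner}) to $\mu_i^\delta$ and $\varphi_i^\delta$. Fatou's lemma for the curvature term, and weak lower semicontinuity for the $\bar\partial$ term, give (\ref{boc}).

We have $G(\mu_i\psi_i,\mu_j\psi_j)=\int\nabla\varphi_i\cdot\nabla\varphi_j=\int\mu_i\mu_jX_i\cdot X_j$. Summing (\ref{boc}) over $i$ and using $a_{ij}=a_{ji}$, we obtain
\begin{equation}\label{sq}
Q(\psi)\ge\frac12\sum_{i,j}a_{ij}\int\mu_i\mu_j|X_i-X_j|^2+c\sum_i\int|\bar\partial X_i|^2 .
\end{equation}
This proves stability.

Suppose now that $\psi$ satisfies (\ref{ker}). By (\ref{sq}) and the irreducibility of $A$, all the $X_i$ are equal to one holomorphic vector field $X$. In a conformal coordinate $z$, let $\xi$ be its component and let $\tilde\mu_i$ be the density of $\mu_i\,dV$ with respect to Euclidean area. Then
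$$\tilde\mu_i\xi=2\partial_{\bar z}\varphi_i,\qquad 2\partial_z(\tilde\mu_i\xi)=-\tilde\mu_i\psi_i .$$
On the open set $\{\xi\ne0\}$ the first equation shows that $\tilde\mu_i\in W^{1,q}_{loc}$. The second then reads
$$
-\psi_i=2\xi'+2\xi\,\partial_z\log\tilde\mu_i .
$$
Apply $2\partial_{\bar z}$ in the sense of distributions and use (\ref{ric}). This gives
$$2\partial_{\bar z}\psi_i=\xi\Big(\sum_ja_{ij}\tilde\mu_j+\theta_i\Big).$$
On the other hand (\ref{ker}) gives $2\partial_{\bar z}\psi_i=\xi\sum_ja_{ij}\tilde\mu_j$. Hence every $\theta_i$ vanishes on $\{X\ne0\}$, and $X$ has at least three zeros. A holomorphic vector field on the sphere with three zeros is zero. Thus the $\varphi_i$ are constant and $\psi=0$. $\Box$

\medskip

We can now finish the proof of Theorem \ref{main}. We say that $(A,h)$ is \emph{admissible} if it satisfies the assumptions of the theorem. The masses $\rho$ stay fixed.

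\medskip
\noindent\emph{Step 1: Uniqueness and sufficiency.} Replacing $A$ by $tA$ replaces $\theta_i$ by $\theta_i+(1-t)m_i\,dV$. So $(tA,h)$ is admissible for $0<t\le1$. By Lemmas \ref{key} and \ref{cont} there is at most one solution, and it is non-degenerate. If (\ref{stab}) holds, Lemma \ref{coer} shows that it exists and minimizes $F$.

\medskip
\noindent\emph{Step 2: If a solution $u$ exists, then $\Lambda_{J,p}\ge0$ for all $J,p$.} Let $h_i^\delta=\exp(e^{\delta\Delta}\log h_i)$ and $A^\delta=(1-\delta)A$. Then $h^\delta\to h$ in $L^q$, and $(A^\delta,h^\delta)$ is admissible with $\theta_i^\delta=e^{\delta\Delta}\theta_i+\delta m_i$. These measures have no atoms. Integrating (\ref{curv}) gives $m_i\le8\pi$, so (\ref{stab}) holds for $(A^\delta,h^\delta)$.

By non-degeneracy, the system for $(A^\delta,h^\delta)$ has solutions $u^\delta\to u$ as $\delta\to0$. By Step 1 they minimize the corresponding free energies. We pass to the limit, using $\log h_i^\delta\to\log h_i$ in $L^1$, and get $F(\mu(u))\le F(\nu)$ for every bounded density $\nu$.

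Take $\nu_i$ uniform on $B(p,r)$ for $i\in J$, and uniform on $S^2$ for $i\notin J$. Since $G\ge0$ and $\log h_i\ge\theta_i(\{p\})G(\cdot,p)-C$,
$$
F(\nu)\le\frac{\Lambda_{J,p}(\rho)}{4\pi}\log\frac1r+C .
$$
Letting $r\to0$ gives $\Lambda_{J,p}\ge0$.

\medskip
\noindent\emph{Step 3: The inequalities are strict.} Suppose a solution exists and $\Lambda_{J,p}=0$. Replace $A$ by $(1-\epsilon)A$ and $h_i$ by $h_ie^{\epsilon m_iG(\cdot,p)}$. This changes $\theta_i$ into $\theta_i+\epsilon m_i\delta_p$. For small $\epsilon>0$ the new data are admissible and close to the old ones, so they have a solution by non-degeneracy. The new value of $\Lambda_{J,p}$ is
$$
\epsilon\sum_{i,j\in J}a_{ij}\rho_i\rho_j-2\epsilon\sum_{i\in J}m_i\rho_i\le-\epsilon\sum_{i\in J}m_i\rho_i<0 .
$$
This contradicts Step 2 and completes the proof of Theorem \ref{main}. $\Box$

\medskip

\noindent{\bf Proof of Corollary \ref{plane}:} Identify $\mathbb R^2\cup\{\infty\}$ with $S^2$. Let $\theta_i=4\pi\sum_{s=0}^N\gamma_{is}\delta_{p_s}$ and $h_i=e^{G\theta_i}$. The total mass of $\theta_i$ is $8\pi-m_i$, so (\ref{curv}) holds. The relation $e^{U_i}dx=\mu_i(u)\,dV$ is a bijection between the solutions of the two problems. The inequalities (\ref{stab}) at the points $p_s$ imply those at all other points. $\Box$

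\begin{rem}\label{sharp}
\rm Let $n=2$, $a_{11}=a_{22}=0$, $a_{12}=1$ and $h_i\equiv1$. Arbitrarily close to $(8\pi,8\pi)$ there are masses with
$$\frac{2\rho_1\rho_2}{\rho_1+\rho_2}<8\pi<\sqrt{\rho_1\rho_2}.$$
They are subcritical, so $F$ has a minimizer by Lemma \ref{coer} with $\theta_i=0$. Let $Y$ be a first spherical harmonic and $\psi_i=Y/\sqrt{\rho_i}$. At the constant solution, $Q(\psi)=2(1-\sqrt{\rho_1\rho_2}/8\pi)\int Y^2<0$. So the minimizer is a second solution. Hence uniqueness fails if $8\pi$ in (\ref{curv}) is replaced by any larger number.
\end{rem}

\section{Proof of Theorem \ref{bol}}

We describe a radial density in $B_1$ by the masses $N_i(s)$ of the discs $B_{e^{-s}}$, $s\ge0$. For a vector $N$ of non-negative, bounded, integrable functions define
\begin{equation}\label{phi}
W_i[N](s)=\frac1{2\pi}\int_0^s\sum_ja_{ij}N_j,\qquad
\Phi(N)_i(s)=\rho_i\frac{\int_s^\infty e^{-2r+W_i[N](r)}dr}{\int_0^\infty e^{-2r+W_i[N](r)}dr}.
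\end{equation}
If $N$ comes from a radial density $\mu$, then $W_i[N](s)$ is the value of $\sum_ja_{ij}G\mu_j$ on $|x|=e^{-s}$. So radial solutions with masses $\rho$ correspond to fixed points of $\Phi$.

The map $\Phi$ is monotone. Indeed, if $N\le\tilde N$, then $W_i[\tilde N]-W_i[N]$ is non-decreasing, and multiplying a probability density by a non-decreasing function can only increase its normalized tails.

\begin{lem}\label{rad}
Let $\rho$ be subcritical. Then $\Phi$ has exactly one fixed point $N^*$, and $N\le\Phi(N)$ implies $N\le N^*$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{rad}:} Let $N\le\Phi(N)$; for instance $N=0$ will do. The iterates $N^l=\Phi^l(N)$ increase. For $l\ge1$ they come from bounded radial densities $\mu^l$. Let $F=H-E$ be the free energy of $B_1$ with $h_i\equiv1$. The density $\mu^{l+1}$ minimizes $H(\nu)-\sum a_{ij}G(\mu_j^l,\nu_i)$. Hence
\begin{align*}
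F(\mu^{l+1})-F(\mu^l)&\le-E(\mu^{l+1}-\mu^l)\\
&=-\frac1{4\pi}\sum_{i,j}a_{ij}\int_0^\infty(N_i^{l+1}-N_i^l)(N_j^{l+1}-N_j^l)\,ds\le0 .
\end{align*}
By Lemma \ref{coer} and (\ref{jen}), the functions $W_i[N^l]$ are uniformly bounded. So the $N^l$ increase to a fixed point.

It remains to prove that the fixed point is unique. Given one, let $s_i(\tau)$, $0<\tau\le\rho_i$, be the inverse function of $N_i$, and let $y_i(\tau)=-N_i'(s_i(\tau))>0$. By (\ref{phi}),
$$
s_i'=-\frac1{y_i},\qquad y_i'(\tau)=2-\frac1{2\pi}\sum_ja_{ij}\int_0^{\rho_j}1_{\{s_j(\tau')>s_i(\tau)\}}\,d\tau' .
$$
Let $\tilde s_i,\tilde y_i$ belong to a second fixed point. Multiply the difference of the equations for $y_i$ and $\tilde y_i$ by $s_i-\tilde s_i$, integrate by parts and sum over $i$. There are no boundary terms. At $\tau=\rho_i$ we have $s_i=\tilde s_i=0$. As $\tau\to0$, both $y_i$ and $\tilde y_i$ tend to $0$ while $s_i-\tilde s_i$ stays bounded.

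Write $D_{ij}=s_j(\tau')-s_i(\tau)$, and define $\tilde D_{ij}$ in the same way. The symmetry of $A$ gives
$$
-\sum_i\int\frac{(y_i-\tilde y_i)^2}{y_i\tilde y_i}\,d\tau=\frac1{8\pi}\sum_{i,j}a_{ij}\iint(\operatorname{sgn}D_{ij}-\operatorname{sgn}\tilde D_{ij})(D_{ij}-\tilde D_{ij})\,d\tau\,d\tau' .
$$
The right hand side is non-negative. Hence $y_i=\tilde y_i$ and $s_i=\tilde s_i$. $\Box$

\medskip

This proves the existence and uniqueness of $V$. We write $W_i^*=W_i[N^*]$, so that $V_i(e^{-s})=V_i(1)+W_i^*(s)$.

For a compact set $K\subset\Omega$ let
$$
\md K=\frac{2\pi}{\operatorname{cap}K},\qquad \operatorname{cap}K=\inf\Big\{\int_\Omega|\nabla f|^2:\ f\in C_c^{0,1}(\Omega),\ f\ge1\mbox{ on }K\Big\}.
$$
In $B_1$ the disc of radius $e^{-s}$ has modulus $s$. We use two classical inequalities; see \cite{Ba}. The first is Carleman's bound $|K|\le e^{-2\md K}|\Omega|$. The second is the Carleman--Nehari inequality
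\begin{equation}\label{neh}
\Big(\int_{\partial\omega}e^{\mathfrak h/2}\Big)^2\ge4\pi\int_\omega e^{\mathfrak h}.
\end{equation}
Here $\mathfrak h$ is harmonic in an open set $O$ with simply connected components and continuous on $\bar O$, and $\omega\subset O$ is an open set with $C^1$ boundary. The general case follows from that of a simply connected $\omega$ by filling the holes and adding over the components.

We call $(O,s)$ a \emph{pair} if either $O=\Omega$ and $s=0$, or $O\Subset\Omega$ is a smooth open set with simply connected components and $\md\bar O\ge s$.

\begin{lem}\label{lev}
Let $(O,s)$ be a pair. Let $f\in C^1(\bar\Omega)$ be positive in $\Omega$, and let $g$ be a bounded measurable function such that $\int_Kf\le2\pi g(r)$ whenever $\md K\ge r$. Let $-\Delta w=f$ in $O$, $w=0$ on $\partial O$. For $0\le\tau<\max w$ put
$$
\phi(\tau)=\int_{\{w>\tau\}}f,\qquad r(\tau)=2\pi\int_0^\tau\frac{d\tau'}{\phi(\tau')} .
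$$
Then for $0<\tau<\max w$
\begin{equation}\label{lev1}
\md\{w\ge\tau\}\ge s+r(\tau),\qquad\tau\le\int_s^{s+r(\tau)}g .
\end{equation}
Moreover, if $\mathfrak h\in C(\bar O)$ is harmonic in $O$, then
\begin{equation}\label{lev2}
\int_{\{w>\tau\}}e^{\mathfrak h}\le e^{-2r(\tau)}\int_Oe^{\mathfrak h}.
\end{equation}
\end{lem}

\noindent{\bf Proof of Lemma \ref{lev}:} Almost every $\tau$ is a regular value of $w$, and then $\int_{\{w=\tau\}}|\nabla w|=\phi(\tau)$. By the coarea formula, the function $r(\min(w,\tau))$ has Dirichlet energy $2\pi r(\tau)$. Extend it by zero, and add $s$ times the capacitary potential of $\bar O$. The sum equals $s+r(\tau)$ on $\{w\ge\tau\}$, and its energy is at most $2\pi(s+r(\tau))$. This proves the first part of (\ref{lev1}).

It follows that $\phi(\tau)\le2\pi g(s+r(\tau))$, that is, $1\le g(s+r(\tau))\,r'(\tau)$. Integration gives the second part.

Let $b(\tau)$ be the left hand side of (\ref{lev2}). By the coarea formula, the Cauchy--Schwarz inequality and (\ref{neh}), for almost every $\tau$
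$$
-b'(\tau)\ge\int_{\{w=\tau\}}\frac{e^{\mathfrak h}}{|\nabla w|}\ge\frac{4\pi b(\tau)}{\phi(\tau)}=2r'(\tau)b(\tau).
$$
Since $b$ is non-increasing, (\ref{lev2}) follows. $\Box$

\medskip

Now let $v$ satisfy (\ref{sub}), and define
$$
N_i(s)=\sup\Big\{\int_Ke^{v_i}:\ \md K\ge s\Big\},\qquad W_i=W_i[N].
$$
By Carleman's bound, $N_i(s)\le Ce^{-2s}$.

\begin{lem}\label{dom}
For every pair $(O,s)$ and every $i$,
\begin{equation}\label{iso}
\int_Oe^{v_i}\le\frac1{2\pi}\Big(\int_{\partial O}e^{v_i/2}\Big)^2\int_0^\infty e^{-2r+W_i(s+r)-W_i(s)}dr .
\end{equation}
Moreover $N\le N^*$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{dom}:} Let $\mathfrak h$ be harmonic in $O$ and equal to $v_i$ on $\partial O$. Apply Lemma \ref{lev} with $f=\sum_ja_{ij}e^{v_j}$ and $g=W_i'$. The maximum principle gives $v_i\le\mathfrak h+w$.

By (\ref{lev1}), $r\ge r(\tau)$ implies $W_i(s+r)-W_i(s)\ge\tau$. Together with (\ref{lev2}) this yields
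$$
\int_{\{w>\tau\}}e^{\mathfrak h}\le\int_Oe^{\mathfrak h}\cdot\int_{\{r:\,W_i(s+r)-W_i(s)\ge\tau\}}2e^{-2r}dr .
$$
Multiply by $e^\tau$, integrate over $\tau>0$ and add $\int_Oe^{\mathfrak h}$ to both sides. We get
$$
\int_Oe^{\mathfrak h+w}\le\int_Oe^{\mathfrak h}\cdot\int_0^\infty2e^{-2r+W_i(s+r)-W_i(s)}dr .
$$
Now (\ref{iso}) follows from (\ref{neh}) with $\omega=O$.

Next let $K$ be the closure of a smooth open set, with $\md K=t$. Let $\zeta$ be $t$ times its capacitary potential. The flux of $\zeta$ through each regular level in $(0,t)$ is $2\pi$. Since $\zeta$ is superharmonic and $\Omega$ is simply connected, the components of $O_s=\{\zeta>s\}$ are simply connected. Also $\md\bar O_s\ge s$. So $(O_s,s)$ is a pair for almost every $s\in(0,t)$.

The function $M(s)=\int_{O_s}e^{v_i}$ is non-increasing, and $M(0)\le\rho_i$. By the coarea formula, the Cauchy--Schwarz inequality and (\ref{iso}),
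$$
-M'(s)\ge\frac1{2\pi}\Big(\int_{\partial O_s}e^{v_i/2}\Big)^2\ge M(s)\frac{e^{-2s+W_i(s)}}{\int_s^\infty e^{-2r+W_i(r)}dr}=-M(s)\frac{\Phi(N)_i'(s)}{\Phi(N)_i(s)} .
$$
Hence $\int_Ke^{v_i}\le\Phi(N)_i(t)$. Any compact set is contained in such a $K$ of nearly the same modulus, and $\Phi(N)_i$ is continuous and decreasing. Therefore $N\le\Phi(N)$, and Lemma \ref{rad} gives $N\le N^*$. $\Box$

\medskip

We now prove the three inequalities of Theorem \ref{bol}. By Lemma \ref{dom}, $W_i\le W_i^*$. For $V$ we have the identity
$$\rho_i=\frac1{2\pi}\Big(\int_{\partial B_1}e^{V_i/2}\Big)^2\int_0^\infty e^{-2r+W_i^*(r)}dr .$$
So (1) follows from (\ref{iso}) with $O=\Omega$. Part (2) follows from (\ref{lev1}) with $O=\Omega$, because $W_i^*(\infty)=V_i(0)-V_i(1)$.

To prove (3), put $k=k(v)$ and $k^*=k(V)$. The two operators are compact and self-adjoint, and their kernels are non-negative. So $k$ and $k^*$ are eigenvalues with non-negative eigenfunctions $\psi$ and $\Psi$. By irreducibility and the strong maximum principle, all their components are positive. After averaging over rotations, $\Psi$ is radial. As a function of $s$ it is increasing and concave, with $\Psi_i(0)=0$ and
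$$
\Psi_i'(s)=\frac1{2\pi k^*}\sum_ja_{ij}\int_s^\infty\Psi_j\,|dN_j^*| .
$$

Let $c>0$ be the least constant such that
\begin{equation}\label{least}
\tau\le c\,\Psi_i(\md\{\psi_i\ge\tau\})\qquad\mbox{for all }i\mbox{ and }0<\tau<\max\psi_i .
\end{equation}
Such a constant exists by (\ref{lev1}) with $g(r)=Ce^{-2r}$. Suppose $\md K\ge r$. Then $K\cap\{\psi_j\ge\tau\}$ has modulus at least $\max(r,\Psi_j^{-1}(\tau/c))$. Using $N\le N^*$ and integrating in $\tau$, we obtain
$$
\int_Ke^{v_j}\psi_j\le c\int_r^\infty\Psi_j\,|dN_j^*| .
$$
So Lemma \ref{lev} applies with $O=\Omega$, $w=\psi_i$, $f=k^{-1}\sum_ja_{ij}e^{v_j}\psi_j$ and $g=c(k^*/k)\Psi_i'$. It shows that (\ref{least}) holds with $ck^*/k$ in place of $c$. Hence $k\le k^*$, and the proof of Theorem \ref{bol} is complete. $\Box$

\section{Proof of Theorems \ref{suz} and \ref{fail}}

\noindent{\bf Proof of Theorem \ref{suz}:} Write $\kappa=\kappa(A)$, and let $B$ attain the minimum in its definition. Then $|b_{ij}|\le\kappa$, so
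\begin{equation}\label{ell1}
x^TAx\le x^TBx\le\kappa\Big(\sum_i|x_i|\Big)^2,\qquad x\in\mathbb R^n .
\end{equation}
In particular $\rho$ is subcritical in case (a) too, and a solution exists by Lemma \ref{coer}. By Lemma \ref{cont} and (\ref{ker}), it suffices to show that $Q(\psi)>0$ for every variation $\psi\ne0$ of every solution with matrix $tA$, $0<t\le1$. Replacing $A$ by $tA$ is the same as replacing $\rho$ by $t\rho$. So it is enough to treat solutions with matrix $A$ and masses at most $\rho$. Since $\log h_i$ is subharmonic, $v_i=\log\mu_i$ then satisfies (\ref{sub}).

In case (b), part (3) of Theorem \ref{bol} gives
$$Q(\psi)\ge(1-k(V))\sum_i\int\mu_i\psi_i^2>0 .$$

In case (a), put $\bar\mu=\sum_i\mu_i$, and define $\tilde\kappa>\kappa$ by $\tilde\kappa\int\bar\mu=8\pi$. The convexity of $v\mapsto\log\sum e^{v_i}$ and (\ref{ell1}) give
$$
-\Delta\log\bar\mu\le\frac1{\bar\mu}\sum_{i,j}a_{ij}\mu_i\mu_j\le\tilde\kappa\bar\mu .
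$$
We use Bol's inequality in the form given in \cite{Su,CCL}: if $-\Delta w\le e^w$ in a simply connected domain and $\int e^w\le8\pi$, then every relatively compact smooth open subset $\omega$ satisfies
$$\Big(\int_{\partial\omega}e^{w/2}\Big)^2\ge\frac12\Big(\int_\omega e^w\Big)\Big(8\pi-\int_\omega e^w\Big).$$
We apply it with $e^w=\tilde\kappa\bar\mu$. The right hand side is the isoperimetric profile of the round sphere of area $8\pi$, whose first non-zero eigenvalue is $1$.

Given $f\in C_c^\infty(\Omega)$, rearrange its positive part around the north pole of that sphere and its negative part around the south pole, with respect to the measure $\tilde\kappa\bar\mu\,dx$. This preserves the distribution of $f$ and does not increase its Dirichlet energy. Hence
$$
\tilde\kappa\min_{c\in\mathbb R}\int\bar\mu(f-c)^2\le\int|\nabla f|^2,\qquad f\in H_0^1(\Omega).
$$
Taking $f=G\eta$, we deduce that $\tilde\kappa\,G(\eta,\eta)\le\int\eta^2/\bar\mu$ whenever $\int\eta=0$.

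Put $\eta_i=\mu_i\psi_i$. The matrix $(G(\eta_i,\eta_j))$ is positive semidefinite. Write $B=\sum_lb^l(b^l)^T$ and apply the last inequality to each function $\sum_ib_i^l\eta_i$. With (\ref{ell1}) and the Cauchy--Schwarz inequality we get
\begin{align*}
\sum_{i,j}a_{ij}G(\eta_i,\eta_j)&\le\sum_{i,j}b_{ij}G(\eta_i,\eta_j)\le\frac1{\tilde\kappa}\int\frac{\sum b_{ij}\eta_i\eta_j}{\bar\mu}\\
&\le\frac\kappa{\tilde\kappa}\int\frac{(\sum|\eta_i|)^2}{\bar\mu}\le\frac\kappa{\tilde\kappa}\sum_i\int\mu_i\psi_i^2 .
\end{align*}
So $Q(\psi)>0$ in case (a) as well.

For the last statement, let $x$ maximize $x^TAx$ on the simplex, and let $\kappa_0$ be the maximum. Then $\kappa_0\le\kappa$ by (\ref{ell1}), and $0\le(Ax)_i\le\kappa_0$ for all $i$. If $A$ is positive semidefinite, take $B=A$. If $A$ has exactly one positive eigenvalue, it is non-positive on the $A$-orthogonal complement of $x$, and we can take $B=(Ax)(Ax)^T/\kappa_0$. In both cases $b_{ii}\le\kappa_0$, so $\kappa=\kappa_0$.

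If $M>8\pi/\kappa$, then $\Lambda_I(\rho)<0$ for $\rho$ close to $Mx$. For such $\rho$ there is no solution on the disc with $h_i\equiv1$. Indeed, a solution would be radial by the method of moving planes, and (\ref{poh}) would give $\Lambda_I(\rho)>0$. $\Box$

\begin{rem}\label{H2}
\rm The strong interaction hypothesis of \cite{LZ2} is that $a^{ii}\le0$, $a^{ij}\ge0$ for $i\ne j$, and $\xi_i:=\sum_ja^{ij}\ge0$. It implies $a_{ij}>0$ for $i\ne j$ \cite[Lemma 2.1]{LZ2}. Delete the first row and column of $A^{-1}$. If the remaining matrix had a positive eigenvalue, its Perron vector would extend to a non-zero $p\ge0$ with $p_1=0$, $A^{-1}p\ge0$ and $(A^{-1}p)_j>0$ for some $j\ne1$. Then $p_1=(AA^{-1}p)_1>0$, which is absurd. By interlacing, $A$ has exactly one positive eigenvalue. The point $x=\xi/\sum\xi_i$ of the simplex satisfies $(Ax)_i=1/\sum\xi_j$ for all $i$. The choice of $B$ made above then gives $\kappa(A)=1/\sum a^{ij}$.
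\end{rem}

For Theorem \ref{fail} we compare two discs. If $V$ is a radial solution in $B_1$ with masses $\sigma$, we write $\lambda_i(\sigma)=e^{V_i(1)}$. By (\ref{poh}),
\begin{equation}\label{lam}
8\pi^2\sum_i\lambda_i(\sigma)=\Lambda_I(\sigma).
\end{equation}

\begin{lem}\label{two}
Let $\rho^*$ be as in Theorem \ref{fail}. There are $\eta\in(0,|\rho^*|/4)$ and $t_0\in(1/2,1)$ with the following property. If $t_0<t<1$, $\sigma+\tau=t\rho^*$ and $|\sigma|=\eta$, then there is no $c\in(0,1]$ such that $\lambda_i(\sigma)=c\lambda_i(\tau)$ for all $i$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{two}:} Otherwise there is a sequence of counterexamples along which $|\sigma|\to0$ and $1-t=o(|\sigma|)$. By (\ref{lam}),
$$
0\le\Lambda_I(\tau)-\Lambda_I(\sigma)=\Lambda_I(t\rho^*)+2\sum_i(tm_i^*-8\pi)\sigma_i .
$$
Since $\Lambda_I(t\rho^*)=O(1-t)$, this gives
\begin{equation}\label{contra}
\sum_i(m_i^*-8\pi)\sigma_i\ge o(|\sigma|).
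\end{equation}

For the solution with masses $\sigma$ we have $W_i'=O(|\sigma|)$. By (\ref{phi}) this gives $N_i(s)\le\sigma_ie^{-s}$, and then $W_i=O(|\sigma|)$. Hence
\begin{equation}\label{prop}
\sigma_i=(\pi+o(1))\lambda_i(\sigma)=(\pi+o(1))\,c\,\lambda_i(\tau).
\end{equation}

Let $V$ be the solution with masses $\tau$. As $\tau\to\rho^*$, we have $\lambda_i(\tau)\to0$ by (\ref{lam}). So $V$ cannot stay bounded above, and $\delta:=\exp(-\frac12\max_iV_i(0))\to0$. Along a subsequence, each function $V_i(\delta x)+2\log\delta$ either converges locally or tends to $-\infty$. The limit is an entire radial solution of a subsystem. Its masses $\sigma^0\ne0$ satisfy $\sigma^0\le\rho^*$ and, by (\ref{poh}), $\Lambda_I(\sigma^0)=0$.

The function $\Lambda_I$ is concave in each variable. It is positive at all vertices of the box $\prod[0,\rho_i^*]$ except $0$ and $\rho^*$, where it vanishes. Since $n\ge2$, these two points are its only zeros in the box. Thus $\sigma^0=\rho^*$.

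It follows that $V_i(0)=-2\log\delta+O(1)$ for all $i$, and that $-rV_i'(r)$ is as close as we wish to $m_i^*/2\pi$ for $R\delta<r<1$ if $R$ is large. Therefore
$$
\lambda_i(\tau)=\delta^{\,m_i^*/2\pi-2+o(1)} .
$$
By (\ref{prop}), $\sigma_i=o(|\sigma|)$ unless $m_i^*=\min_jm_j^*$. This minimum is less than $8\pi$, because $\sum_i\rho_i^*(m_i^*-8\pi)=0$ and the $m_i^*$ are not all equal. This contradicts (\ref{contra}). $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{fail}:} Take $\eta$ and $t\in(t_0,1)$ as in Lemma \ref{two}, and let $\rho=t\rho^*$. Let $\Omega_0$ be the union of the unit discs centered at $(\pm2,0)$, and let $P=\{x_1>0\}$. Choose smooth simply connected domains $\Omega_1\supset\Omega_2\supset\cdots\supset\Omega_0$, symmetric under $x_1\mapsto-x_1$, which shrink to the two discs and the segment between them. Their Green's functions decrease to that of $\Omega_0$.

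Let $F_l=H-E_l$ be the free energy of $\Omega_l$. By Lemma \ref{coer}, it has a minimizer $\mu^l$ among the densities with
\begin{equation}\label{con}
\sum_i\int_P\mu_i\le\eta .
\end{equation}
As in that lemma, $\mu^l$ also minimizes the convex functional obtained by linearizing $E_l$ at $\mu^l$. Hence
\begin{equation}\label{kkt}
\mu_i^l=c_i\exp\Big(\sum_ja_{ij}G_{\Omega_l}\mu_j^l-\ell\,1_P\Big)
\end{equation}
with constants $c_i>0$ and a multiplier $\ell\ge0$. The multiplier vanishes if (\ref{con}) is strict. The same applies to any constrained minimizer on $\Omega_0$.

Suppose that equality holds in (\ref{con}) for infinitely many $l$. Since $G_{\Omega_l}\le G_{\Omega_1}$, the entropies $S(\mu^l)$ are bounded. A subsequence converges weakly in $L^1$ to a density $\mu$ on $\Omega_0$ with equality in (\ref{con}). For fixed $l'$ we have $\limsup E_l(\mu^l)\le E_{l'}(\mu)$, and $E_{l'}(\mu)\to E_0(\mu)$ as $l'\to\infty$. So $F_0(\mu)\le\liminf F_l(\mu^l)$. Since $F_l\le F_0$ on densities supported in $\Omega_0$, $\mu$ is a constrained minimizer of $F_0$.

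By Talenti's theorem \cite{Ta}, symmetric decreasing rearrangement in each disc does not increase $F_0$. So we may assume that $\mu$ is radial in each disc. Let $\sigma$ and $\tau$ be its masses in the right and left discs. By (\ref{kkt}), $\log\mu$ is a radial solution in each disc, and $\lambda_i(\sigma)=e^{-\ell}\lambda_i(\tau)$ for all $i$. This contradicts Lemma \ref{two}.

So for large $l$ the inequality (\ref{con}) is strict, and $\mu^l$ comes from a solution of (\ref{dir}) on $\Omega_l$. It has less than half of its total mass in $P$. Its mirror image is therefore a second solution. $\Box$

\section{Appendix: The Bochner and Pohozaev identities}

Let $\mu>0$ and $\varphi$ be smooth functions on the round sphere $(S^2,g)$ of area one, and let $X=\nabla\varphi/\mu$. Then
\begin{equation}\label{bochner}
\int\frac{(\Delta\varphi)^2}\mu=\int\mu|X|^2(8\pi-\Delta\log\mu)+4\int\mu|\bar\partial X|^2 .
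\end{equation}

\noindent{\bf Proof of (\ref{bochner}):} The metric $\hat g=\mu g$ has Gauss curvature $\hat K=(8\pi-\Delta\log\mu)/2\mu$, and $X$ is the $\hat g$-gradient of $\varphi$. Bochner's formula gives
$$
\int(\hat\Delta\varphi)^2d\hat V=\int\big(|\hat\nabla^2\varphi|_{\hat g}^2+\hat K|X|_{\hat g}^2\big)d\hat V .
$$
Splitting the Hessian into its trace and its trace-free part, we have $|\hat\nabla^2\varphi|_{\hat g}^2=\frac12(\hat\Delta\varphi)^2+2|\bar\partial X|^2$. It remains to insert $\hat\Delta=\mu^{-1}\Delta$, $d\hat V=\mu\,dV$ and $|X|_{\hat g}^2=\mu|X|^2$. $\Box$

\medskip

Let $V$ be a smooth radial solution of $\Delta V_i+\sum_ja_{ij}e^{V_j}=0$, and let $\sigma_i(r)=\int_{B_r}e^{V_i}$. Then
\begin{equation}\label{poh}
8\pi^2r^2\sum_ie^{V_i(r)}=\Lambda_I(\sigma(r)).
\end{equation}

\noindent{\bf Proof of (\ref{poh}):} Both sides vanish at $r=0$. We have $\sigma_i'=2\pi re^{V_i}$ and $2\pi rV_i'=-\sum_ja_{ij}\sigma_j$. So both sides have the derivative $\sum_i\sigma_i'(8\pi-2\sum_ja_{ij}\sigma_j)$. $\Box$

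\medskip

For an entire solution of finite mass, the left hand side of (\ref{poh}) tends to $0$ along a sequence $r\to\infty$. Hence its masses satisfy $\Lambda_I=0$.

\end{document}
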